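# Dilution of a random walk in a planar incompressible medium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how fast the transition probabilities of a nearest-neighbour walk in $\mathbb Z^2$ can decay when the counting measure is invariant. For a flow of intensity $\beta$ the optimal rate is $1/(t+\beta t^{3/2})$, and stratified media reach it. In every stationary medium the mean entropy at time $t$ is at most $\frac32\log t+C$. No ellipticity, mixing or growth condition on the stream function is assumed. The proof cuts any finite planar medium into cells of at most $k$ sites which retain the walk for a time of order $k^{2/3}$. Its main tool is an inequality of Hersch type for non-symmetric operators with bounded determinant.

*AMS subject classifications: 60J27, 60K37, 35J15.*
*Key words and phrases: doubly stochastic chain, stream function, heat kernel, harmonic coordinates, monotone map.*

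## 1. Introduction

Consider a continuous-time Markov chain $(X_t)_{t\ge0}$ on a simple planar graph, the main example being $\mathbb Z^2$. It jumps from $x$ to a neighbour $y$ at rate $q(x,y)\ge0$. We call $q$ a *medium* if, for every site $x$,

$$\sum_y q(x,y)=\sum_y q(y,x)\le1. \tag{1}$$

The equality says that the counting measure is invariant, so that the chain describes a particle diffusing in a steady incompressible flow. The inequality fixes the unit of time. We ask over how many sites such a flow can spread the particle in time $t$, that is, how small the transition probabilities $p_t(x,y)$ can be.

When the flow is weak at large scales, one finds the behaviour of simple random walk. Two-sided Gaussian bounds hold for diffusions whose stream function is bounded (Osada [20]) or in BMO (Qian and Xi [21]). Kozma and Tóth [13] proved a central limit theorem in elliptic stationary media with a square integrable stream function.

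Stronger flows dilute faster. For the stratified model of Matheron and de Marsily [17], in the lattice version of Campanino and Petritis [7], the averaged return probability has order $t^{-5/4}$ [8]. For the randomly oriented Manhattan lattice the rate $t^{-4/3}$ is expected, and transience was recently established by Bou-Rabee and Peres [3]. Armstrong, Bou-Rabee and Kuusi [2] obtained a continuum of superdiffusive exponents for self-similar flows. All these results concern particular laws. For a general medium, the only lower bound known to us is $\sup_yp_t(x,y)\ge ct^{-2}$, which holds because the walk makes $O(t)$ jumps. The lower bounds of Nobili and Pottel [19] require a velocity that decays in time.

For reversible chains, planarity alone is known to limit dilution. This goes back to the eigenvalue inequality of Hersch [12]. Lee [14] showed, under a tail condition on the degrees, that local limits of finite planar graphs have spectral dimension at most two. These proofs depend on self-adjointness. Without it, the closest results we know are the quadratic lower bound of Gerencsér [10] for mixing times on a cycle, and the limit on enhanced dissipation found by Bruè, Coti Zelati and Marconi [6] for a fixed regular Hamiltonian flow on a compact surface.

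In this article we solve the extremal problem under the sole hypothesis (1). The optimal exponent is $3/2$, and we obtain the dependence on the intensity of the flow up to absolute constants. In particular no planar medium dilutes faster, up to a constant, than the best stratified one. We also treat diffusions in $\mathbb R^2$.

## 2. Statement of the results

### 2.1 Notations and results

The letters $C$ and $c_0$ denote positive absolute constants, which may change from line to line. We write $P_x$ and $E_x$ for the law of the walk started at $x$, and $\mathbb E$ for the average over a random medium.

**Definition 2.1.**

- The *conductance* and the *flux* of an edge are $c(x,y)=\frac12(q(x,y)+q(y,x))$ and $j(x,y)=q(x,y)-q(y,x)$.
- The *intensity* of the flow at $x$ is $b(x)=\frac12\sum_y|j(x,y)|\in[0,1]$.
- For $\beta\ge0$ and $t>0$, set $N_\beta(t)=t+\beta t^{3/2}$.
- A medium on $\mathbb Z^2$ is *stratified* if it is invariant under horizontal translations. A random medium is *stationary* if its law is invariant under all translations.

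Our main result is the following.

**Theorem 2.2.**

*1. Let $q$ be a stationary medium on $\mathbb Z^2$ and $\beta^2=\mathbb E\,b(0)^2$. For $t\ge1$ and $K\ge1$,*

$$\mathbb E\,P_0\Big(p_t(0,X_t)\le\frac1{KN_\beta(t)}\Big)\le CK^{-1/4}.$$

*2. For $t\ge1$ and $0\le\beta\le1$,*

$$\frac{c_0}{N_\beta(t)}\le\inf_q\ \sup_{x,y}\,p_t(x,y)\le\frac C{N_\beta(t)},$$

*where the infimum is over all media on $\mathbb Z^2$ with $\sup_x b(x)\le\beta$. The upper bound is reached by a periodic stratified medium with all rates at least $1/8$.*

The lower bounds come from a statement on whole trajectories. Given a partition of the sites into *cells*, let $\tau$ be the first time at which the walk leaves the cell of $X_0$.

**Theorem 2.3.** *Let $q$ be a medium on a finite planar graph with vertex set $V$, and $\beta^2=|V|^{-1}\sum_xb(x)^2$. For all real $k\ge1$ and $t>0$, there is a partition of $V$ into cells of at most $k$ sites such that*

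$$\frac1{|V|}\sum_{x\in V}P_x(\tau\le t)\le C\sqrt t\,\Big(k^{-1/2}+(\beta/k)^{1/3}\Big).$$

The degrees need not be bounded. Here is the version for diffusions.

**Theorem 2.4.** *Let $v$ be a smooth, bounded, divergence-free field on $\mathbb R^2$. Let $\Lambda_n=[-n,n]^2$ and $\beta^2=\limsup_n|\Lambda_n|^{-1}\int_{\Lambda_n}|v|^2$. For $t>0$ and $K\ge1$, the transition density of the diffusion generated by $\Delta+v\cdot\nabla$ satisfies*

$$\limsup_{n\to\infty}\frac1{|\Lambda_n|}\int_{\Lambda_n}P_x\Big(p_t(x,X_t)\le\frac1{KN_\beta(t)}\Big)dx\le CK^{-1/4}.$$

### 2.2 Interpretation; corollaries

We first explain the form of $N_\beta$ heuristically. The flow derives from a stream function $H$ and runs along its level lines. As in the averaging theory of Freidlin and Wentzell [9], $H$ is therefore a slow variable. Up to time $t$, the walk stays in a layer where $H$ varies by about $h=1+\beta\sqrt t$.

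In this layer the generator resembles $\operatorname{div}((I+HJ)\nabla)$ with $|H|\le h$, where $J$ is the rotation by $\pi/2$. Such a medium may have diffusivity $h^2$ in one direction, and energy estimates only bound the visited area by $th^2$, which is of order $t^2$. But the coefficient matrix has determinant at most $2h^2$, and in the plane a gain in one direction is paid for in the other. For effective tensors, this phenomenon is familiar from the Hall effect in composites (Milton [18]). Section 4 establishes a form of it that needs no homogenization. The visited area is then $th=N_\beta(t)$.

**Corollary 2.5.** *In a stationary medium on $\mathbb Z^2$, for $t\ge1$,*

$$\mathbb E\Big[-\sum_yp_t(0,y)\log p_t(0,y)\Big]\le\log N_\beta(t)+C\le\tfrac32\log t+C.$$

*Moreover, almost surely, for all large $t$,*

$$\sup_yp_t(0,y)\ge\sum_yp_t(0,y)^2\ge c_0\,t^{-3/2}(\log t)^{-5}.$$

In this sense the spectral dimension of a planar incompressible medium is at most three. The extremal medium of Theorem 2.2 depends on $t$, but the value three is attained by a single medium.

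**Proposition 2.6.** *There is a stationary, ergodic, stratified medium on $\mathbb Z^2$, with all rates at least $1/8$, such that $\sup_{x,y}p_t(x,y)\le Ct^{-3/2}\log^2(4t)$ for all $t\ge1$.*

## 3. Preliminaries

In Sections 3 and 5 the graph is finite, connected and drawn in the plane, and $c>0$ on every edge. Orient each edge arbitrarily, $e=(e^-,e^+)$. For $f:V\to\mathbb R$, let $df(e)=f(e^+)-f(e^-)$ and $\bar f(e)=\frac12(f(e^+)+f(e^-))$.

Let $\mathcal L$ be the generator, $\mathcal L^*$ its adjoint in $\ell^2(V)$ and $\mathcal S=\frac12(\mathcal L+\mathcal L^*)$. Set

$$D(f,g)=-\sum_xg\,\mathcal Sf=\sum_ec(e)\,df(e)\,dg(e),\qquad D(f)=D(f,f).$$

By (1), $j$ is divergence-free, so $\sum_ej(e)\,d(fg)(e)=0$. This gives

$$\mathcal E(f,g):=-\sum_xg\,\mathcal Lf=D(f,g)+\sum_ej(e)\,\bar f(e)\,dg(e). \tag{2}$$

We shall often use that $|j|\le2c$ and $\sum_yc(x,y)\le1$.

### 3.1 Oscillations along a trajectory

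Write $\omega_t(f)=\sup_{s,s'\le t}|f(X_s)-f(X_{s'})|$. The next estimate uses the forward-backward decomposition of Lyons and Zheng [16].

**Lemma 3.1.** *Suppose that $\mathcal Lf=\mathcal Sw+\zeta$, with $D(f)\le A$, $D(w)\le A$ and $\sum_x|\zeta(x)|\le B$. Then, for every $U\subset V$,*

$$\sum_{x\in U}E_x\,\omega_t(f)\le16\sqrt{|U|\,tA}+2tB.$$

*Given $f$ and $\zeta$, such a $w$ exists as soon as $|\mathcal E(f,g)+\sum_x\zeta g|^2\le A\,D(g)$ for all $g$.*

*Proof of the lemma.* The last assertion is the Riesz representation theorem for the form $D$.

Start the walk from the uniform law. Let $M^f$ and $M^w$ be the Dynkin martingales of $f$ and $w$. Let $M^*$ be that of $w$ for the reversed chain $(X_{t-s})_{s\le t}$, whose generator is $\mathcal L^*$. Adding the definitions,

$$M^w_s+M^*_t-M^*_{t-s}=-2\int_0^s\mathcal Sw(X_r)\,dr.$$

Each of the three martingales has variance at most $2tA/|V|$ at time $t$. By Doob's inequality, $Z=\sup_{s\le t}|M_s^f+\int_0^s\mathcal Sw(X_r)dr|$ has $L^2$ norm at most $5\sqrt{2tA/|V|}$. Hence $\sum_xE_xZ^2\le64\,tA$.

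Now $\omega_t(f)\le2Z+2\int_0^t|\zeta(X_r)|dr$. We apply the Cauchy–Schwarz inequality to the first term and the invariance of the counting measure to the second. $\square$

### 3.2 Behaviour of the stream function

Since $j$ is divergence-free and the graph is plane, there is a function $H$ on the faces, unique up to a constant, such that

$$j(e)=H(e^{\rm left})-H(e^{\rm right}).$$

Here $e^{\rm left}$ and $e^{\rm right}$ are the faces on the two sides of $e$. We call $H$ a *stream function*. The *level* $\ell(x)$ of a site is the minimum of $H$ over the faces around $x$. When one turns once around $x$, the positive increments of $H$ sum to $b(x)$. On these faces we therefore have

$$\ell(x)\le H\le\ell(x)+b(x). \tag{3}$$

**Lemma 3.2.** *With $\beta^2=|V|^{-1}\sum_xb(x)^2$, we have $\sum_xE_x\,\omega_t(\ell)\le48\,|V|\,\beta\sqrt t$.*

*Proof of the lemma.* Let $m(e)=\max(b(e^-),b(e^+))$, so that $\sum_ec(e)m(e)^2\le|V|\beta^2$. Let $H(e)$ be the mean of $H(e^{\rm left})$ and $H(e^{\rm right})$. By (3),

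$$|d\ell(e)|\le m(e),\qquad|\bar\ell(e)-H(e)|\le m(e).$$

In particular $D(\ell)\le|V|\beta^2$. The flow $j(e)H(e)$ has stream function $H^2/2$, so it is divergence-free and $\sum_ej(e)H(e)\,dg(e)=0$. Subtracting this from (2),

$$|\mathcal E(\ell,g)|\le3\sum_ec(e)m(e)|dg(e)|\le3\sqrt{|V|\beta^2D(g)}.$$

Lemma 3.1 applies with $A=9|V|\beta^2$ and $\zeta=0$. $\square$

## 4. Planar operators with bounded determinant

Call *admissible* a smooth matrix field $a=\sigma+HJ$ on $\mathbb R^2$ with the following properties: $\sigma$ is symmetric positive definite, and outside a compact set $H$ is constant and $\sigma$ is a constant multiple of the identity. Note that $\det a=\det\sigma+H^2$. This section proves the following inequality, whose constant does not depend on the ellipticity of $a$.

**Proposition 4.1.** *Let $a$ be admissible with $\det a\le h^2$, and let $m$ be an absolutely continuous probability measure on $\mathbb R^2$. There is $\varphi\in C_c^\infty(\mathbb R^2;[0,1])$ such that*

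$$m(\varphi=1)\ge\frac1{200},\qquad m(\varphi=0)\ge\frac14,\qquad\int|\operatorname{div}(a\nabla\varphi)|\le Ch.$$

Dividing $a$ by $h$, we assume that $h=1$.

### 4.1 Reduction to a monotone map

Let $\mathcal M$ be the set of smooth maps $G:\mathbb R^2\to\mathbb R^2$ such that $\det DG\le1$ and $DG\,\xi\cdot\xi\ge\kappa|\xi|^2$ everywhere, for some $\kappa=\kappa(G)>0$. Such a map satisfies

$$(G(z')-G(z))\cdot(z'-z)\ge\kappa|z'-z|^2. \tag{4}$$

It is thus a diffeomorphism of the plane, and it does not increase areas. Writing $\operatorname{adj}$ for the adjugate matrix, set

$$L_G\psi=\operatorname{tr}\big(\operatorname{adj}(DG)\,D^2\psi\big).$$

These objects behave well under affine maps. If $T(w)=z+Aw$ with $\det A>0$, let $G_T=(\det A)^{-1}A^{\mathsf T}\,G\circ T$. Then $G_T\in\mathcal M$ and $L_{G_T}(\psi\circ T)=\det A\cdot(L_G\psi)\circ T$, so that

$$\int|L_{G_T}(\psi\circ T)|=\int|L_G\psi|. \tag{5}$$

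The next lemma relies on the injectivity of planar harmonic coordinates. This is the classical Radó–Kneser–Choquet phenomenon; see Alessandrini and Nesi [1] for non-symmetric coefficients. We give the short proof available in the smooth case.

**Lemma 4.2.** *There are a diffeomorphism $F$ of $\mathbb R^2$ and $G\in\mathcal M$ such that, for all $\psi\in C_c^\infty$,*

$$\int|\operatorname{div}(a\nabla(\psi\circ F))|=\int|L_G\psi|.$$

*Proof of the lemma.* Let $a_\infty$ be the value of $a$ at infinity. The Lax–Milgram theorem, in the space of functions with gradient in $L^2$ modulo constants, gives $w_1,w_2$ with

$$\operatorname{div}(a\nabla w_i)=-\operatorname{div}((a-a_\infty)\nabla x_i).$$

These functions are smooth. They are harmonic near infinity and have finite energy, so $\nabla w_i=O(|x|^{-2})$. Thus $F=(x_1+w_1,x_2+w_2)$ is proper, $DF\to I$ at infinity, and $\operatorname{div}(a\nabla F_i)=0$.

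We use the theorem of Hartman and Wintner [11]: a non-constant solution of a planar elliptic equation, with smooth coefficients and no term of order zero, has isolated critical points, and its gradient has negative index at each of them. For $\xi\ne0$, the gradient of $\xi\cdot F$ tends to $\xi$ at infinity, so its indices sum to zero. It therefore never vanishes. Hence $\det DF>0$, and $F$, a proper local diffeomorphism of the plane, is a diffeomorphism.

Set $\tilde a=(DF\,a\,DF^{\mathsf T}/\det DF)\circ F^{-1}$. Then $\det\tilde a\le1$, the symmetric part of $\tilde a$ is uniformly positive, and

$$\operatorname{div}(a\nabla(\psi\circ F))=\det DF\cdot(\operatorname{div}(\tilde a\nabla\psi))\circ F.$$

Taking for $\psi$ the coordinate functions shows that the columns of $\tilde a$ are divergence-free. Therefore $\operatorname{div}(\tilde a\nabla\psi)=\operatorname{tr}(\tilde aD^2\psi)$, and the rows of $\operatorname{adj}\tilde a$ are gradients. We define $G$ by $DG=\operatorname{adj}\tilde a$. $\square$

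### 4.2 Cut-off functions in a strip

The image of a parallelogram under $G$ may be very long. We first show that its convex hull is thin. The argument is a quantitative form of the near convexity of ranges of monotone operators, as in Brezis and Haraux [5].

**Lemma 4.3.** *Let $G\in\mathcal M$ and $P=z+[-1,1]e+[-1,1]f$, with $\det(e,f)>0$. There are reals $\alpha,\alpha'$ with $\max(|\alpha|,|\alpha'|)=1$ such that*

$$\operatorname{osc}_P\big((\alpha e+\alpha'f)\cdot G\big)\le100\det(e,f).$$

*Proof of the lemma.* Replacing $G$ by $G_T$, we may take $P=[-1,1]^2$. Let $\Gamma$ be the convex hull of $G(P)$. By John's theorem, there are a point $p_0$ and a centred ellipse $\mathsf E$, with semi-axes $d\ge\delta>0$, such that

$$p_0+\mathsf E\subset\Gamma\subset p_0+2\mathsf E.$$

Let $p\in p_0+\frac12\mathsf E$ and $y=G^{-1}(p)$. For $y'\in P$, (4) gives

$$(G(y')-p)\cdot y\le(G(y')-p)\cdot y'\le\tfrac52d\cdot\sqrt2\le4d.$$

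By convexity, $\xi\cdot y\le4d$ for all $\xi\in\Gamma-p$, and in particular for all $\xi\in\frac12\mathsf E$. So $y$ lies in a fixed ellipse with semi-axes $8$ and $8d/\delta$. The image of this ellipse contains $p_0+\frac12\mathsf E$. As $G$ does not increase areas,

$$\pi d\delta/4\le64\pi d/\delta,$$

that is, $\delta\le16$. The width of $\Gamma$ along the minor axis of $\mathsf E$ is thus at most $64$. We take $(\alpha,\alpha')$ along this axis; its length is at most $\sqrt2$. $\square$

**Lemma 4.4.** *Let $G\in\mathcal M$. For any disc of radius $r$, there is $\psi\in C_c^\infty(\mathbb R^2;[0,1])$, equal to $1$ on the disc and supported in a strip of width $4r$, such that $\int|L_G\psi|\le C$.*

*Proof of the lemma.* Let $z$ be the centre of the disc and $\eta=2r$. For $|e|\ge\eta$, set

$$f(e)=\eta Je/|e|,\qquad R(e)=z+[-1,1]e+[-1,1]f(e).$$

Say that $e$ is *good* if $\operatorname{osc}_{R(e)}(e\cdot G)\le300\eta|e|$. By (4), a good vector satisfies $2\kappa|e|^2\le300\eta|e|$, so good vectors have bounded length.

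For any $e$ with $|e|\ge\eta$, apply Lemma 4.3 to the rectangle $R'$ obtained by dilating $R(e)$ by $3$ about $z$. We get $e'=\alpha e+\alpha'f(e)$, with $\max(|\alpha|,|\alpha'|)=1$, such that

$$\operatorname{osc}_{R'}(e'\cdot G)\le300\eta|e|. \tag{6}$$

Suppose that $|\alpha|=1$. Then $|2e'|\ge2|e|$. Relative to $z$, the points of $R(2e')$ have component at most $2|e|+\eta$ along $e$ and at most $3\eta$ along $f(e)$. So $R(2e')\subset R'$, and (6) shows that $2e'$ is good.

When $|e|=\eta$, the rectangle is a square, and we can arrange that $|\alpha|=1$ by replacing $e$ by $Je$. Good vectors therefore exist. Choose a good $e$ whose length exceeds half the supremum of their lengths. For this vector the case $|\alpha|=1$ is impossible. Hence $f(e)=\pm(e'-\alpha e)$ and

$$\operatorname{osc}_{R(e)}(f(e)\cdot G)\le600\eta|e|.$$

Let $T(w)=z+w_1e+w_2f(e)$. We have shown that the two components of $G_T$ have oscillations at most $300$ and $600$ on $[-1,1]^2$. Fix $\chi\in C_c^\infty((-1,1)^2;[0,1])$, equal to $1$ on $[-\frac12,\frac12]^2$. The symmetric part of $\operatorname{adj}DG_T$ is positive, with trace $\operatorname{div}G_T$. Consequently

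$$\int|L_{G_T}\chi|\le\|D^2\chi\|_\infty\int_{[-1,1]^2}\operatorname{div}G_T\le1800\,\|D^2\chi\|_\infty.$$

By (5), the function $\psi=\chi\circ T^{-1}$ has the required properties. $\square$

### 4.3 Balancing the measure

*Proof of Proposition 4.1.* We use Lemma 4.2 and still write $m$ for the image of $m$ under $F$. Call a closed strip *heavy* if its measure is at least $3/4$. Two non-parallel heavy strips meet in a parallelogram of measure at least $1/2$. By absolute continuity, the areas of these parallelograms have a positive infimum.

Choose a pair for which the area is less than twice this infimum. By (5), we may assume that the two strips are $[0,1]\times\mathbb R$ and $\mathbb R\times[0,1]$. Any two non-parallel heavy strips then meet in an area larger than $1/2$.

Cut $[0,1]^2$ into $100$ equal squares. One of them has measure at least $1/200$, and it lies in a disc of radius $r=\sqrt2/20$. Let $\psi$ be given by Lemma 4.4 for this disc. The strip supporting $\psi$ makes an angle at least $\pi/4$ with one of the two chosen strips, and meets it in an area at most $4\sqrt2\,r=2/5$. It is therefore not heavy, and $m(\psi=0)\ge1/4$. We take $\varphi=\psi\circ F$. $\square$

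## 5. Reduction of the network to a planar operator

We return to the setting of Section 3. The next proposition splits an arbitrary set of sites when the stream function is bounded.

**Proposition 5.1.** *There is an absolute constant $C_1$ with the following property. Suppose that $|H|\le h$, with $h\ge1$, and let $U\subset V$ with $|U|\ge C_1h$. Then there is $f:V\to[0,1]$ such that $\{f\ge2/3\}$ and $\{f\le1/3\}$ each contain at least $|U|/400$ points of $U$, and*

$$\sum_{x\in U}E_x\,\omega_t(f)\le C\big(\sqrt{|U|\,th}+th\big),\qquad t>0.$$

### 5.1 Thickening the graph

To each site $x$ attach a square $Q_x$ of side $2$. To each edge $e$ attach the rectangle $R_e=[0,1]\times[0,c(e)]$, with coordinates $(s,r)$. Glue the ends $s=0$ and $s=1$ of $R_e$ isometrically to segments $I(e^-,e)\subset\partial Q_{e^-}$ and $I(e^+,e)\subset\partial Q_{e^+}$, respecting orientations. Since $\sum_yc(x,y)\le1$, the segments $I(x,e)$ can be placed disjointly in the interior of one side of $Q_x$, in the cyclic order of the edges at $x$.

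The result is a flat surface $\Omega$ with polygonal boundary, which is a thickening of the plane graph. We embed a slight enlargement of $\Omega$ in $\mathbb R^2$ by an orientation-preserving diffeomorphism. The components of $\mathbb R^2\setminus\Omega$ correspond to the faces. The sides $r=0$ and $r=c(e)$ of $R_e$ border $e^{\rm right}$ and $e^{\rm left}$ respectively. Integrals and gradients on $Q_x$ and $R_e$ will refer to the flat metric.

*Extension of functions.* Define a Lipschitz map from $\Omega$ to the simplex of probability vectors on $V$, equal to $\delta_x$ on $Q_x$ and to $(1-s)\delta_{e^-}+s\delta_{e^+}$ on $R_e$. Extend it to a Lipschitz map $(\chi_x)_{x\in V}$ from $\mathbb R^2$ to the simplex, constant outside a compact set. For $g:V\to\mathbb R$, let $\tilde g=\sum_xg(x)\chi_x$. The flat Dirichlet integral of $\tilde g$ over $\Omega$ is $D(g)$.

*The symmetric part.* In the coordinates of the plane, the flat Dirichlet integral has the form $\int\sigma_0\nabla u\cdot\nabla u$, where $\sigma_0$ is smooth near $\Omega$, symmetric and positive, with $\det\sigma_0=1$. Cutting off $\log\sigma_0$, we extend $\sigma_0$ to the plane with the same properties, so that it equals $I$ near infinity.

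Let $\sigma=\theta\sigma_0$, where $\theta$ is smooth, takes values in $[\varepsilon,1]$, equals $1$ on $\Omega$ and equals $\varepsilon$ outside the $\varepsilon$-neighbourhood of $\Omega$. As $\varepsilon\to0$, $\int\sigma\nabla\tilde g\cdot\nabla\tilde g$ tends to $D(g)$. The form $D$ is positive definite on the finite-dimensional space of functions modulo constants. We can therefore fix $\varepsilon$ such that

$$\int\sigma\nabla\tilde g\cdot\nabla\tilde g\le2D(g)\quad\text{for all }g. \tag{7}$$

*The antisymmetric part.* Fix a smooth non-decreasing $\gamma:[0,1]\to[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. On each component of $\mathbb R^2\setminus\Omega$, let $\hat H$ be the value of $H$ on the corresponding face. On $R_e$, let

$$\hat H=H(e^{\rm right})+j(e)\,\gamma(r/c(e)).$$

The same formulas extend $\hat H$ smoothly to a thin collar inside each $\partial Q_x$, where we cut it off. Then $\hat H$ is smooth and $|\hat H|\le h$. The field $a=\sigma+\hat HJ$ is admissible, and $\det a\le2h^2$.

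### 5.2 Return to the graph

*Proof of Proposition 5.1.* Let $m$ be the normalized flat area on $\bigcup_{x\in U}Q_x$, and let $\varphi$ be given by Proposition 4.1. Then

$$\int\sigma\nabla\varphi\cdot\nabla\varphi=-\int\varphi\operatorname{div}(a\nabla\varphi)\le Ch. \tag{8}$$

Let $f(x)$ be the mean of $\varphi$ on $Q_x$. The Poincaré and trace inequalities in a square give

$$\sum_x\Big(\int_{Q_x}|\varphi-f(x)|^2+\int_{\partial Q_x}|\varphi-f(x)|^2\Big)\le Ch. \tag{9}$$

By (9), the part of $\{\varphi=1\}$ that lies in squares with $f(x)<2/3$ has area at most $Ch$. Hence $f\ge2/3$ on at least $|U|/200-Ch$ points of $U$. In the same way, $f\le1/3$ on at least $|U|/4-Ch$ points of $U$. This gives the first assertion when $C_1$ is large enough.

For an edge $e$, set $\varphi_e(r)=\int_0^1\varphi(s,r)\,ds$. Let $\delta_e$ be the maximum of $|\varphi_e(r)-f(x)|$ over $r\in[0,c(e)]$ and $x\in\{e^-,e^+\}$. The number $\varphi_e(r)$ differs from the mean of $\varphi$ on $R_e$ by at most $\int_{R_e}|\partial_r\varphi|$. That mean differs from the mean on $I(x,e)$ by at most $c(e)^{-1}\int_{R_e}|\partial_s\varphi|$. Since $c(e)\le1$, the Cauchy–Schwarz inequality yields

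$$c(e)\delta_e^2\le C\int_{R_e}|\nabla\varphi|^2+C\sum_{x=e^\pm}\int_{I(x,e)}|\varphi-f(x)|^2.$$

Summing over the edges and using (8) and (9),

$$D(f)\le4\sum_ec(e)\delta_e^2\le Ch. \tag{10}$$

We now compare the antisymmetric parts. The function $\tilde g$ is constant on each square, and $\hat H$ is constant on each face. So the form $d\hat H\wedge d\tilde g$ is carried by the rectangles. Integrating by parts,

$$\int\hat HJ\nabla\varphi\cdot\nabla\tilde g=-\int\varphi\,d\hat H\wedge d\tilde g=\sum_edg(e)\int_{R_e}\varphi\,\partial_r\hat H=\sum_ej(e)\,\varphi_e^*\,dg(e),$$

where $\varphi_e^*$ is a weighted average of the $\varphi_e(r)$. In particular $|\bar f(e)-\varphi_e^*|\le\delta_e$.

Set $\zeta(x)=\int\chi_x\operatorname{div}(a\nabla\varphi)$. Then $\sum_x|\zeta(x)|\le Ch$ and $\sum_x\zeta g=-\int a\nabla\varphi\cdot\nabla\tilde g$. By (2),

$$\mathcal E(f,g)+\sum_x\zeta g=D(f,g)-\int\sigma\nabla\varphi\cdot\nabla\tilde g+\sum_ej(e)(\bar f(e)-\varphi_e^*)\,dg(e).$$

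By (7), (8) and (10), each of the three terms is at most $C\sqrt{hD(g)}$ in absolute value. Lemma 3.1, with $A$ and $B$ of order $h$, completes the proof. $\square$

## 6. Analysis of some stratified media

Let $u:\mathbb Z\to[-\frac12,\frac12]$ and $0\le\beta\le1$. From $(x,y)\in\mathbb Z^2$, let the walk jump to $(x,y\pm1)$ at rate $1/4$ and to $(x\pm1,y)$ at rate $(1\pm\beta u(y))/4$. This is a stratified medium with $b\le\beta$ and all rates at least $1/8$.

On $\ell^2(\mathbb Z)$, let $\Delta$ be the discrete Laplacian, and set

$$A_\alpha=-\Delta-i\alpha u,\qquad\Psi(\alpha)=\inf\{\|(A_\alpha-i\lambda)f\|:\ \lambda\in\mathbb R,\ \|f\|=1\}.$$

The operator $A_\alpha$ is bounded and accretive. Wei's theorem on m-accretive operators [22, Theorem 1.3] gives $\|e^{-sA_\alpha}\|\le e^{\pi/2-s\Psi(\alpha)}$ for $s\ge0$.

**Lemma 6.1.** *Suppose that $\Psi(\alpha)\ge\psi(|\alpha|)$ for $|\alpha|\le2$, with $\psi\ge0$ non-decreasing. Then*

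$$\sup p_t\le C\min\Big(\frac1t,\ \frac1{\beta\sqrt t}\int_0^2e^{-t\psi(\alpha)/12}\,d\alpha\Big).$$

*Proof of the lemma.* At horizontal frequency $\theta$, the generator acts as $-\frac14A_\alpha-\frac12(1-\cos\theta)$, with $\alpha=2\beta\sin\theta$. By the Feynman–Kac formula, the kernel of $e^{-sA_\alpha}$ is dominated by that of $e^{s\Delta}$. Its rows and columns thus have $\ell^2$ norm at most $Cs^{-1/4}$. Cutting the time into three equal parts and inverting the Fourier transform,

$$\sup p_t\le\frac C{\sqrt t}\int_{-\pi}^{\pi}e^{-t(1-\cos\theta)/2}\,e^{-t\Psi(2\beta\sin\theta)/12}\,d\theta.$$

The first exponential gives the first bound. For the second bound we keep the other exponential, reduce to $[0,\pi/2]$ by symmetry and use $2\sin\theta\ge\theta$. $\square$

Let $\Phi$ be a primitive of $u$, that is, $\Phi(y)-\Phi(y-1)=u(y)$. For an interval $I\subset\mathbb Z$, define the *flux variance*

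$$W(I)=\min_{\lambda,\mu\in\mathbb R}\frac1{|I|}\sum_{y\in I}(\Phi(y)-\lambda y-\mu)^2.$$

Brémont [4] showed that variances of the flux govern the horizontal Fourier transform of a stratified walk. The form we need is a discrete version of an estimate of Wei [22, Section 4].

**Lemma 6.2.** *Suppose that $\mathbb Z$ is partitioned into intervals $I$ of $L$ points, with $W(I)\ge W$ for each of them. Then $\Psi(\alpha)\ge c_0\min(L^{-2},\alpha^2W)$.*

*Proof of the lemma.* Let $\|f\|=1$, $g=(A_\alpha-i\lambda)f$ and $\varepsilon=\|g\|$. With $\nabla f(y)=f(y+1)-f(y)$, we have $0<\|\nabla f\|^2=\operatorname{Re}\langle g,f\rangle\le\varepsilon$. Some interval of the partition therefore satisfies

$$\sum_I\big(\varepsilon^{-1}|\nabla f|^2+\varepsilon^{-2}|g|^2\big)\le2\sum_I|f|^2\ne0.$$

Rescale $f$ and $g$ so that $\max_I|f|=1$. Then $\sum_I|\nabla f|^2\le2\varepsilon L$ and $\sum_I|g|\le\sqrt2\,\varepsilon L$. We may assume that $\varepsilon L^2\le1/8$. This gives $\sum_I|\nabla f|\le1/2$, so $|f|\ge1/2$ on $I$.

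Put $\rho=\nabla f/f$. When $y-1$ and $y$ belong to $I$, the definition of $g$ reads

$$-i(\alpha u(y)+\lambda)=\rho(y)-\rho(y-1)+\frac{(\nabla f(y-1))^2}{f(y)f(y-1)}+\frac{g(y)}{f(y)}.$$

Sum in $y$ and take imaginary parts. For some real $\mu$, we get $|\alpha\Phi(y)+\lambda y-\mu|\le|\rho(y)|+C\varepsilon L$ on $I$. Hence $\alpha^2W\le C\varepsilon+C\varepsilon^2L^2\le C\varepsilon$. $\square$

Second differences vanish on affine functions. So if $|I|=4m$ and $I'$ is the first half of $I$, then

$$W(I)\ge\frac1{16|I|}\sum_{y\in I'}\big(\Phi(y)-2\Phi(y+m)+\Phi(y+2m)\big)^2. \tag{11}$$

*Proof of the upper bound in Theorem 2.2.* Let $M\ge4$ be a power of $4$ with $\sqrt t\le M\le4\sqrt t$. Take $u(y)=\operatorname{dist}(y,2M\mathbb Z)/(2M)$.

Let $L\in[4,M]$ be a power of $4$. On each interval $[nL,(n+1)L)$, the function $u$ is affine with slope $\pm1/(2M)$. The second differences in (11) equal $\pm m^2/(2M)$, so $W\ge c_0L^4/M^2$.

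For $M^{-2}\le|\alpha|\le2$, choose the smallest such $L$ with $L^3\ge M/|\alpha|$. Lemma 6.2 gives $\Psi(\alpha)\ge c_0(|\alpha|/M)^{2/3}$, hence $t\Psi(\alpha)\ge c_0(t|\alpha|)^{2/3}$. The integral in Lemma 6.1 is then at most $M^{-2}+C/t\le C/t$. Therefore

$$\sup p_t\le C\min(t^{-1},\beta^{-1}t^{-3/2})\le C/N_\beta(t).\qquad\square$$

*Proof of Proposition 2.6.* For $n\ge0$, let $r_n(y)=1$ if $y$ modulo $2\cdot4^n$ lies in $[0,4^n)$, and $r_n(y)=-1$ otherwise. Take $\beta=1$ and

$$u=\sum_{n\ge0}\frac{r_n}{4(n+1)^2}.$$

Let $m=4^n$ and $L=4m$, and apply (11) to an interval of $L$ points starting at a multiple of $L$. For $p>n$, $r_p$ is constant on this interval. For $p<n$, the primitive of $r_p$ has period $m$. So only $r_n$ contributes.

The second difference of its primitive is $-2\sum_{y<z\le y+m}r_n(z)$. As $y$ runs through $I'$, this describes one period of a triangular wave of amplitude $2m$. Hence $W\ge c_0L^2/(n+1)^4$.

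For $0<|\alpha|\le2$, choose the smallest $n$ with $L^2/(n+1)^2\ge1/|\alpha|$. Lemma 6.2 gives $\Psi(\alpha)\ge c_0|\alpha|/\log^2(4/|\alpha|)$. Splitting at $\alpha=1/t$, we see that the integral in Lemma 6.1 is at most $Ct^{-1}\log^2(4t)$.

Finally, $u$ extends continuously to the $2$-adic integers. Replace $u$ by $u(\cdot+\xi)$, where $\xi$ has the Haar law. The medium becomes stationary and ergodic, and the same estimates hold with shifted intervals. $\square$

## 7. Proof of the theorems

### 7.1 Cutting the medium into cells

*Proof of Theorem 2.3.* Delete the edges with $c=0$. By Jensen's inequality, it suffices to treat each connected component. Set

$$h=\max\big(1,(\beta^2k)^{1/3}\big).$$

As $\beta\le1$, we have $k\ge C_1h$ once $k$ exceeds an absolute constant. For smaller $k$, the partition into single sites works, because $P_x(\tau\le t)\le\min(1,t)\le\sqrt t$. We thus assume that $k\ge C_1h$.

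*Layers.* For $s\in[0,h)$ and $i\in\mathbb Z$, let

$$V_i=\{x:\ s+ih\le\ell(x)<s+(i+1)h\}.$$

If $s$ is uniform, a given trajectory changes layer by time $t$ with probability at most $\omega_t(\ell)/h$. By Lemma 3.2, we can fix $s$ such that

$$\sum_xP_x(X\text{ changes layer by time }t)\le48\,|V|\,\beta\sqrt t/h. \tag{12}$$

*Truncated media.* Project $H$ onto the interval $[s+ih,\,s+(i+1)h+1]$ and subtract the midpoint of this interval. We obtain a function $H_i$ on the faces with $|H_i|\le h$. Let $j_i$ be the associated flow and $q_i=c+j_i/2$.

Since $|j_i|\le|j|\le2c$, the rates $q_i$ are non-negative, and they form a medium with the same conductances as $q$. By (3), $q_i(x,\cdot)=q(x,\cdot)$ for $x\in V_i$. The two walks started in $V_i$ thus have the same law until they leave $V_i$.

*Splitting a layer.* We split recursively, as Lipton and Tarjan [15] do with separators. Let $U\subset V_i$ with $|U|>k$, and let $f$ be given by Proposition 5.1 for $q_i$ and $U$. For $\xi\in(1/3,2/3)$, each of the sets $U\cap\{f>\xi\}$ and $U\cap\{f\le\xi\}$ has at most $\frac{399}{400}|U|$ points.

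If $\xi$ is uniform, a given trajectory meets both sets by time $t$ with probability at most $3\omega_t(f)$. So we can fix $\xi$ such that, for the walk in $q_i$,

$$\sum_{x\in U}P_x(X\text{ meets both parts of }U\text{ by time }t)\le C\big(\sqrt{|U|\,th}+th\big). \tag{13}$$

Starting from the layers, split until every set has at most $k$ points. The final sets are the cells.

*Summation.* Suppose that a trajectory stays in its layer but leaves its cell. Consider the smallest set $U$ of the construction that contains the whole trajectory. This set was split, and the trajectory is counted in (13) for it.

The split sets containing a given site have more than $k$ points, and their sizes increase by a factor at least $400/399$. Summing over all split sets,

$$\sum_U|U|^{1/2}=\sum_x\sum_{U\ni x}|U|^{-1/2}\le\frac{C|V|}{\sqrt k},\qquad\sum_U1=\sum_x\sum_{U\ni x}|U|^{-1}\le\frac{C|V|}k.$$

With (12) and (13), this gives

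$$\frac1{|V|}\sum_xP_x(\tau\le t)\le C\Big(\frac{\beta\sqrt t}h+\sqrt{\frac{th}k}+\frac{th}k\Big).$$

The left-hand side is at most $1$, so the last term can be absorbed in the previous one. Finally $\beta/h\le(\beta/k)^{1/3}$ and $\sqrt{h/k}=\max(k^{-1/2},(\beta/k)^{1/3})$. $\square$

### 7.2 Conclusion

*Theorem 2.2.* Let $q$ be a medium on $\mathbb Z^2$ and $\Lambda=\{1,\dots,n\}^2$. Define rates on $\Lambda\times\{0,1\}$ as follows.

- On the copy $0$ use $q(x,y)$, and on the copy $1$ use $q(y,x)$.
- From $(x,0)$ to $(x,1)$ use $\sum_{y\notin\Lambda}q(x,y)$.
- From $(x,1)$ to $(x,0)$ use $\sum_{y\notin\Lambda}q(y,x)$.

Condition (1) holds. The graph is planar, as one sees by drawing the two copies on the two halves of a sphere. Its mean square intensity satisfies

$$\beta_n^2\le n^{-2}\sum_{x\in\Lambda}b(x)^2+4/n.$$

Apply Theorem 2.3 to this medium and restrict the cells to the copy $0$. The walk in $\mathbb Z^2$ agrees with the new walk until it leaves $\Lambda$. By invariance of the counting measure, $\sum_{x\in\Lambda}P_x(X\text{ leaves }\Lambda\text{ by time }t)\le4nt$. Moreover, for $\eta>0$, the sites $y$ of the cell of $x$ with $p_t(x,y)\le\eta$ carry a probability at most $k\eta$. Hence

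$$\frac1{n^2}\sum_{x\in\Lambda}P_x\big(p_t(x,X_t)\le\eta\big)\le k\eta+\frac{4t}n+C\sqrt t\,\big(k^{-1/2}+(\beta_n/k)^{1/3}\big). \tag{14}$$

Take $\eta=1/(KN_\beta(t))$ and $k=K^{3/4}N_\beta(t)$. Then each of the quantities

$$k\eta,\qquad\sqrt{t/k},\qquad\sqrt t\,(\beta/k)^{1/3}$$

is at most $K^{-1/4}$.

In the stationary case we take expectations in (14), use $\mathbb E\beta_n^{1/3}\le(\beta^2+4/n)^{1/6}$, and let $n\to\infty$. This proves the first point.

Now suppose that $\sup b\le\beta$. For a large absolute $K$ and for large $n$, the right-hand side of (14) is less than $1$. So $p_t(x,y)>\eta$ for some $x$ and $y$. This is the lower bound of the second point. The upper bound was proved in Section 6. $\square$

*Corollary 2.5.* By Theorem 2.2, the variable $-\log(N_\beta(t)\,p_t(0,X_t))$ exceeds $s\ge0$ with averaged probability at most $Ce^{-s/4}$. Integrating in $s$ gives the entropy bound.

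Next take $t=2^n$ and $K=n^5$. By Markov's inequality and the Borel–Cantelli lemma, almost surely for large $n$,

$$P_0\Big(p_t(0,X_t)>\frac1{KN_\beta(t)}\Big)\ge\frac12,\qquad\text{so that}\qquad\sum_yp_t(0,y)^2\ge\frac1{2n^5N_\beta(2^n)}.$$

The last sum is non-increasing in $t$, because the semigroup contracts $\ell^2$. This covers the intermediate times. $\square$

*Theorem 2.4.* Write $\Delta+v\cdot\nabla=\operatorname{div}((I+HJ)\nabla)$, where $|\nabla H|=|v|$. Subtract from $H$ its mean on $\Lambda_{2n}$. Multiply the result by $\chi(\cdot/n)$, where $\chi\in C_c^\infty((-2,2)^2)$ equals $1$ near $[-1,1]^2$. We still write $H$ for the new function. By the Poincaré inequality,

$$\int|\nabla H|^2\le C(\beta^2+o(1))\,n^2.$$

The diffusion is unchanged until it leaves $\Lambda_n$. Since $v$ is bounded, the probability that this happens by time $t$, averaged over the starting points in $\Lambda_n$, tends to $0$.

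Lemma 3.1 holds for these diffusions when $f,w\in C_c^\infty$, with $\mathcal S=\Delta$ and integrals in place of sums. Indeed Lebesgue measure is invariant, the reversed process has stream function $-H$, and Doob's inequality can be applied at each starting point and then integrated. Here $\mathcal LH=\Delta H$. Taking $f=w=H$ and $U=\Lambda_n$, we get

$$\int_{\Lambda_n}E_x\,\omega_t(H)\,dx\le C(\beta+o(1))\,|\Lambda_n|\sqrt t.$$

We now follow Section 7.1, with areas in place of cardinalities. Cut $\Lambda_n$ into layers according to the value of $H$. Take $H_i=\gamma_i(H)$, where $\gamma_i$ is smooth, bounded by $h$, and has derivative $1$ near the $i$-th interval. The field $I+H_iJ$ is admissible, with determinant at most $2h^2$.

To split a Borel set $U$, apply Proposition 4.1 to the uniform law on $U$. Then apply Lemma 3.1 with $f=\varphi$, $w=0$ and $\zeta=\operatorname{div}((I+H_iJ)\nabla\varphi)$; the energy of $\varphi$ is bounded as in (8). This gives (13), with no lower bound on the area of $U$. The summation is unchanged, so the cells have area at most $k$ and satisfy the bound of Theorem 2.3 up to an error $o(1)$, for any $k>0$. We conclude with the choice of $k$ and $\eta$ made after (14). $\square$

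### 7.3 Remarks

Theorem 2.2 does not locate the mass of $p_t(0,\cdot)$. A constant drift shows that no polynomial lower bound on $p_t(0,0)$ holds in this generality. For a deterministic medium, (14) concerns most starting points and says nothing about a prescribed one.

We do not know whether the logarithm in Proposition 2.6 can be removed. In other words, does a single medium satisfy $\sup_{x,y}p_t(x,y)\le Ct^{-3/2}$ at all times?

The steadiness of the flow enters through Lemma 3.2. Planarity enters through the stream function and through Lemma 4.2. It would be interesting to know how $N_\beta(t)$ changes when a small density of crossing edges is allowed, or when the medium varies slowly in time.
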